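\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{{\mathbb R}}
\def\D{{\mathcal D}}
\def\les{\lesssim}
\def\eps{\epsilon}
\def\px{\partial_x}

\begin{document}

\title[Global smoothing and subpolynomial growth]{Global smoothing and subpolynomial growth for generalized KdV and Ostrovsky equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the generalized Korteweg--de Vries equation on the real line with a nonlinearity of degree at least four, allowing a rotation term with positive dispersion. Smoothing estimates for such equations are usually proved on the local existence interval, and they deteriorate when iterated. We prove a smoothing estimate for large data that holds for all times, with a constant of size $\exp(C\sqrt{\log t})$, even when solitons are present. As a result, the quartic equation is globally well-posed in $H^s$ for every $s$ above the scaling exponent $-\frac16$, and the focusing quintic KdV equation is globally well-posed below the soliton mass for every $s>0$. In addition, the Sobolev norms of any solution that stays bounded in $H^1$ grow more slowly than every power of time. The proof combines a bilinear virial identity with an induction on the frequency scale.
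\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the long time behavior of real valued solutions of
\begin{equation}\label{eq}
\left\{\begin{array}{l}
u_t+u_{xxx}-\gamma\px^{-1}u+\mu\,\px(u^k)=0,\quad x\in\R,\ t\in\R,\\
u(x,0)=f(x),
\end{array}\right.
\end{equation}
where $\mu=\pm1$ and $k\geq2$ is an integer. For $k=2$ this is Ostrovsky's model for long waves in a rotating fluid, \cite{ostr}. For $\gamma=0$ it is the generalized KdV equation, whose integrable cases are $k=2,3$. We write $L=\px^3-\gamma\px^{-1}$. A smoothing estimate asserts that $u(t)-e^{-tL}f$ is more regular than $f$. Since the work of Bourgain such estimates have had two principal uses. They produce global solutions below the regularity of a conservation law, \cite{bou98}, and they bound the higher Sobolev norms of solutions that do not scatter, \cite{bou96}.

Erdo\u{g}an and Tzirakis, \cite{et}, proved that for $k=2$ and $\gamma>0$ the nonlinear part gains up to half a derivative on the local existence interval, and that the first Picard iterate gains nothing when $k=2$ and $\gamma\leq0$. For higher powers smoothing does not rely on rotation, \cite{cs}; see also \cite{yyy} for the generalized Ostrovsky equation. To use a local estimate globally, one adds the errors made on a large number of short intervals. The loss in this step limits both applications.

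The quartic KdV equation is the basic example. It has solitons, so large solutions need not scatter, and its scaling exponent is $s=-\frac16$. Gr\"unrock, \cite{gr}, proved local well-posedness for $s>-\frac16$ and global well-posedness for $s\geq0$. Tao, \cite{taoq}, and Koch and Marzuola, \cite{km}, treated small data and perturbations of a soliton in critical spaces. For large data, global well-posedness was extended to $s>-\frac1{42}$ in \cite{gps} by the $I$-method of \cite{ckstt}, and to $s>-\frac1{24}$ by Correia, \cite{cor}. For the focusing quintic equation below the soliton mass, it was obtained for $s>\frac34$ in \cite{flp} and for $s>\frac6{13}$ in \cite{mswx}, while the scaling exponent is $0$. (The defocusing quintic equation scatters in $L^2$, \cite{dod17}.) As for higher Sobolev norms, the bounds that go back to Bourgain, \cite{bou96}, and Staffilani, \cite{st}, are polynomial in time. Bourgain asked, mainly for periodic problems, whether such growth is in fact subpolynomial, see \cite{bou00}. We are not aware of such a bound for general large solutions of \eqref{eq} in a non-integrable case with solitons.

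Here we remove almost all of the loss when $k\geq4$ and $\gamma\leq0$. By an $H^s$ solution we mean the solution given by the local theory in Proposition~\ref{prop:local}, which is the limit in $C^0_tH^s_x$ of smooth solutions. Our main result is the following.

\begin{theorem}\label{thm1}
Let $k=4$, $\gamma\leq0$, $s>-\frac16$, and $0\leq a<\min(3s+\frac12,\frac12)$. Then \eqref{eq} is globally well-posed for real valued data in $H^s(\R)$, and for all $t\in\R$
\begin{equation}\label{main}
\|u(t)-e^{-tL}f\|_{H^{s+a}}\leq C\exp\big(C\sqrt{\log(2+|t|)}\,\big),
\end{equation}
where $C=C(s,a,\gamma,\|f\|_{H^s})$. In particular, $\|u(t)\|_{H^s}\les_\eps(1+|t|)^\eps$ for every $\eps>0$.
\end{theorem}

The estimate \eqref{main} fails at $s=-\frac16$ for every $a>0$, as we show in the Appendix. For higher powers solutions may blow up. The next theorem shows that an $H^1$ bound is all that is needed.

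\begin{theorem}\label{thm2}
Let $k\geq4$, $\mu=\pm1$, $\gamma\leq0$, $s\geq1$, and $0\leq a<1$. Let $u$ be an $H^s$ solution of \eqref{eq} on an interval $I\ni0$, and assume that $\sup_{t\in I}\|u(t)\|_{H^1}\leq R$. Then \eqref{main} holds for all $t\in I$, with $C=C(k,s,a,\gamma,R,\|f\|_{H^s})$.
\end{theorem}

When $\gamma=0$, conservation of energy supplies the $H^1$ bound for all defocusing equations and for the quartic equation. Our last result covers the whole subcritical range of the focusing quintic equation. Let $Q$ be the positive, even, decaying solution of $Q''+Q^5=Q$.

\begin{theorem}\label{thm3}
Let $k=5$, $\mu=1$, $\gamma=0$, and $s>0$. If $f\in H^s(\R)$ is real valued and $\|f\|_{L^2}<\|Q\|_{L^2}$, then the solution is global. Moreover, \eqref{main} holds for some $a=a(s)>0$, with $C$ depending on $s$, $\|f\|_{H^s}$, and $\|Q\|_{L^2}-\|f\|_{L^2}$.
\end{theorem}

The idea of the proof is as follows. We split the solution at a frequency $K$. The low frequency part $b$ may contain solitons, so it satisfies no time-independent Strichartz estimate. However, a linear wave $v$ of frequency $M\gg K$ overtakes each piece of the mass of $b$ only once. A virial identity turns this into the bound $\|bv\|_{L^2_{t,x}}\les M^{-1}\|b\|_{L^\infty_tL^2_x}$, valid for as long as little mass crosses the frequency $K$. On such a time interval the frequencies above a large multiple $K'$ of $K$ evolve linearly, and little mass crosses $K'$, in both cases up to a relative error $K^{-\delta}$. We can therefore join $K^{\delta/2}$ such intervals and recover the same estimates with $K'$ in place of $K$. Each step multiplies the frequency by a constant and the time by a power of the frequency. Hence time $T$ is reached at frequency $\exp(C\sqrt{\log T})$.

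Several ingredients are borrowed. Induction on frequency over long time intervals was introduced by Dodson, \cite{dod12}, who combined it with the $I$-method for radial Schr\"odinger equations in \cite{dod19}. Bilinear virial identities come from \cite{pv}, \cite{cgt}, and for KdV type equations from \cite{tao2}. Ifrim and Tataru, \cite{it}, use frequency localized versions of them for small data. The use of bilinear estimates for the quartic nonlinearity follows \cite{gr}, \cite{taoq}, \cite{km}. The new point is an estimate, Proposition~\ref{prop:flux}, that lets the virial bound for a large non-dispersing wave reproduce itself on a longer time scale.

We do not treat $k=2,3$ or $\gamma>0$, and in particular not the equation for which smoothing is proved in \cite{et}. Our multilinear estimate needs at least five factors, and for $\gamma>0$ very long waves can travel together with short ones, which destroys a sign in the virial identity. Large data global well-posedness at $s=-\frac16$ is also left open.

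Section 2 fixes the notation and records a lemma on linear waves. Section 3 contains the multilinear estimates, the induction, and the proofs of the theorems. Section 4 is an Appendix on the scaling exponent.

\section{Notation}
We set $\widehat f(\xi)=(2\pi)^{-1/2}\int f(x)e^{-ix\xi}dx$. The multiplier of $\px^{-1}$ is $1/(i\xi)$, and that of $e^{-tL}$ is $e^{it\phi(\xi)}$ with $\phi(\xi)=\xi^3-\gamma/\xi$. After a rescaling we may assume that $-1\leq\gamma\leq0$. Because of the symmetry $(x,t)\to(-x,-t)$ we consider only positive times.

The letters $K,M,N$ denote powers of $2$. Fix a smooth even function $0\leq\chi\leq1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $P_{\leq N}$ have multiplier $\chi(\xi/N)$, and let $P_N=P_{\leq N}-P_{\leq N/2}$. Frequencies and translations always refer to the $x$ variable. Space-time norms and integrals are taken over $\R\times J$, where $J$ is a compact interval with left endpoint $t_0$.

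A real solution is called \emph{smooth} if $u\in C^0_tH^m_x$ for all $m$ and $\px^{-1}u\in C^0_tL^2_x$. By the usual energy argument, smooth solutions are determined by their data and conserve the $L^2$ norm.

A \emph{free wave} is a function $e^{-tL}g$ with $g\in L^2$. For right continuous $w:J\to L^2$ we use the $V^2$ norm of \cite{kt}, \cite{hhk}:
$$
\|w\|_V=\sup_{t\in J}\|w(t)\|_{L^2}+\sup_{t_1<\dots<t_n}\Big(\sum_i\|e^{t_{i+1}L}w(t_{i+1})-e^{t_iL}w(t_i)\|_{L^2}^2\Big)^{1/2}.
$$
Testing against functions that are free waves on each interval of a partition gives
\begin{equation}\label{dual}
\Big\|\int_{t_0}^te^{-(t-t')L}F(t')\,dt'\Big\|_V\les\sup_{\|v\|_V\leq1}\Big|\iint vF\,dx\,dt\Big|.
\end{equation}

The following lemma is standard, see \cite{hhk}. We include the proof to display the dependence on $J$.

\begin{lemma}\label{lem}
Let $N\geq2$, and let $w,w'$ have frequencies in the sets $S,S'\subset[-2N,2N]$, respectively.

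\noindent{\rm(a)} If $|\xi|\geq N/2$ on $S$, then $\|w\|_{L^6_{t,x}}\les N^{-1/6}\|w\|_V$.

\noindent{\rm(b)} Suppose that $\|hv\|_{L^2_{t,x}}\leq A_1\|v\|_V$ for all free waves $v$ with frequencies in $S$, and that $\|h\|_{L^2_tL^\infty_x}\leq A_2$. Then
$$\|hw\|_{L^2_{t,x}}\les A_1\log(2+A_2/A_1)\|w\|_V.$$

\noindent{\rm(c)} If $|\xi^2-\xi'^2|\gtrsim N^2$ on $S\times S'$, then
$$\|ww'\|_{L^2_{t,x}}\les N^{-1}\log^2\big(N(2+|J|)\big)\|w\|_V\|w'\|_V.$$
\end{lemma}

\begin{proof}
Let $\|w\|_V=1$. Stop each time $e^{tL}w$ has moved by $2^{-n}$ in $L^2$. This gives a function that is a free wave on each of $O(4^n)$ intervals and lies within $2^{-n}$ of $w$ in $L^\infty_tL^2_x$. Taking differences, we write $w=\sum_{n\geq0}w_n$, where $w_n$ consists of $O(4^n)$ free waves of norm $O(2^{-n})$, with frequencies in $S$, on disjoint time intervals.

Since $\gamma\leq0$, we have $|\phi''(\xi)|\geq6|\xi|$. Van der Corput's lemma and the $TT^*$ argument give (a) for free waves. Thus $\|w_n\|_{L^6}\les N^{-1/6}4^{n/6}2^{-n}$, which is summable. Part (b) follows from $\|hw_n\|_{L^2}\les\min(A_1,2^{-n}A_2)$.

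The map $(\xi,\xi')\mapsto(\xi+\xi',\phi(\xi)+\phi(\xi'))$ is at most four-to-one away from $\xi+\xi'=0$. Its Jacobian is
$$|\phi'(\xi)-\phi'(\xi')|=|\xi^2-\xi'^2|\Big(3-\frac{\gamma}{\xi^2\xi'^2}\Big)\gtrsim N^2.$$
By Plancherel's theorem, (c) holds for two free waves without the logarithm. Now apply (b) to each factor in turn, using $\|w\|_{L^2_tL^\infty_x}\les(N|J|)^{1/2}\|w\|_V$.
\end{proof}

\section{Induction on the frequency scale}
Throughout this section $k\geq4$, and $\alpha,\theta,\sigma$ are fixed numbers with
\begin{equation}\label{par}
\begin{gathered}
0<\alpha<\tfrac16,\qquad 0<\theta\leq\tfrac12+\alpha,\qquad \tfrac12-\theta\leq\sigma\leq\tfrac12,\\
\delta_0:=1-2\alpha-(k-3)\theta>0.
\end{gathered}
\end{equation}
They will be chosen differently for each theorem. We also fix $0<\eps<\delta_0/3$ and set $\delta=\delta_0-3\eps$. Note that
\begin{equation}\label{par2}
\sigma\geq-\alpha,\qquad (k-1)\theta\leq2-\delta_0.
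\end{equation}
The a priori information on the solution will be measured by
$$
\|f\|_{*K}=\sup_{N\geq K}\max\Big\{N^{-\alpha}\|P_{\leq N}f\|_{L^2},\ N^{-\theta}\|\widehat{P_{\leq N}f}\|_{L^1},\ N^{\sigma}\|P_Nf\|_{L^2}\Big\}.
$$
This norm is nonincreasing in $K$ and invariant under $e^{-tL}$.

Let $c=\frac1{80k}$, and choose powers of $2$, in this order, so that
$$
D\geq2k+2,\quad C_1\geq20D/c,\quad C_2\geq8C_1,\quad C_3\geq C_2/c,\quad C_4\geq2kC_3.
$$
We also take $C_2$ larger than an absolute constant that appears after \eqref{Z} below. Implicit constants may depend on all these parameters, but never on $K$ or $J$. We call $(K,J)$ \emph{admissible} if $K$ is sufficiently large in terms of the parameters and $|J|\leq\exp(\log^2K)$. In that case the logarithmic factor in Lemma~\ref{lem}(c) is $O(N^\eps)$ for $N\geq K$.

Fix an admissible pair. We decompose
$$u=\sum_{N\geq K}u_N,\qquad u_K=P_{\leq K}u,\qquad u_N=P_Nu\ \text{ for }N>K.$$
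For $N>K$, a function $w$ has \emph{type $N$} if its frequencies lie in $N/2\leq|\xi|\leq2N$, and we set $\|w\|_{(N)}=N^\sigma\|w\|_V$. It has \emph{type $K$} if its frequencies lie in $|\xi|\leq2K$, and then we set
$$
\|w\|_{(K)}=\max\Big\{K^{-\alpha}\|w\|_{L^\infty_tL^2_x},\ K^{-\theta}\|w\|_{L^\infty_{t,x}},\ K^{-\alpha}\sup_{M,v}M^{1-\eps}\|wv\|_{L^2_{t,x}}\Big\}.
$$
The supremum is over $M\geq C_2K$ and $v$ of type $M$ with $\|v\|_V\leq1$. Finally, let
$$
\|u\|_Y=\|u\|_{Y(K,J)}=\sup_{N\geq K}\|u_N\|_{(N)},\qquad \|u\|_{Z^r}=\sup_{N>K}N^r\|u_N\|_V.
$$
All these norms are translation invariant, so convolution with an $L^1$ kernel is bounded on them. They do not increase when $J$ is shortened. By \eqref{par}, \eqref{par2}, Bernstein's inequality and Lemma~\ref{lem}(c), a function $w$ of any type $N\geq K$ satisfies
\begin{align}
\|w\|_{L^\infty_{t,x}}&\les N^\theta\|w\|_{(N)},\label{inf}\\
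\|wv\|_{L^2_{t,x}}&\les N^\alpha M^{-1+\eps}\|w\|_{(N)}\|v\|_V,\label{bil}
\end{align}
where $v$ has type $M\geq\max(8N,C_2K)$. For the same reasons,
\begin{equation}\label{emb}
\|w\|_{(K)}\les K^\sigma\|w\|_V\ \text{ for $w$ of type $K$},\qquad \|e^{-tL}f\|_Y\les\|f\|_{*K}.
\end{equation}

The next two propositions estimate the nonlinearity.

\begin{proposition}\label{prop:multi}
Let $5\leq m\leq2k$, and let $w_1,\dots,w_m$ have types $N=N_1\geq\dots\geq N_m$ with $N\geq C_3K$. Let $A(x,t)$ be bounded, with frequencies in $|\xi|\leq cN/10$. Then
$$
\Big|\iint Aw_1\cdots w_m\,dx\,dt\Big|\les N^{-1-2\sigma-\delta-\eps+(m-k-1)\theta}\|A\|_{L^\infty}\prod_j\|w_j\|_{(N_j)},
$$
and the integral vanishes unless $N_2\geq8cN$.
\end{proposition}

\begin{proof}
If the integral is nonzero, then $N/2\leq4kN_2+cN/10$, which implies $N_2\geq8cN$. Normalize all the norms to be $1$. Call $w_j$ \emph{low} if $N_j<cN$, and \emph{high} otherwise. Since $cN\geq C_2K$, the bound \eqref{bil} applies to the product of a low factor with $w_1$ or $w_2$, and each high factor satisfies $\|w_j\|_{L^6}\les N^{-1/6-\sigma}$. The exponent in the claim equals
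$$p=2(\alpha-1+\eps-\sigma)+(m-4)\theta.$$
Let $\kappa=(\alpha+\sigma)+(\theta+\sigma-\frac12)\geq0$. In each case below, the factors that are not mentioned are estimated by \eqref{inf}.

Case 1) At least two factors are low. We pair them with $w_1$ and $w_2$ and use \eqref{bil} twice. This gives $N^p$.

Case 2) Exactly one factor is low. We pair it with $w_1$ and place three other factors in $L^6$. This gives
$$N^{\alpha-1+\eps-\sigma}\,N^{-\frac12-3\sigma}\,N^{(m-5)\theta}=N^{p-\kappa-\eps}.$$

Case 3) All factors are high and $m\geq6$. We place six of them in $L^6$ and obtain $N^{-1-6\sigma+(m-6)\theta}=N^{p-2\kappa-2\eps}$.

Case 4) All factors are high and $m=5$. Their frequencies satisfy $|\xi_j|\geq\rho:=cN/2$ and $|\xi_1+\dots+\xi_5|\leq\rho/5$. If every $|\xi_j|$ were within $\rho/10$ of $|\xi_1|$, then, five being odd, the sum would have modulus at least $3\rho/5$. Now cut each frequency support into $O(1)$ intervals of length $\rho/100$. In every contributing choice of five intervals, two of them satisfy $\big||\xi|-|\xi'|\big|\geq\rho/20$ throughout. We apply Lemma~\ref{lem}(c) to these two factors and place the other three in $L^6$. Since $-\sigma\leq\alpha$, the result is no larger than in Case 2.
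\end{proof}

There are $O(N^\eps)$ choices of types with a given maximum $N$, so the factor $N^{-\eps}$ pays for summing over them. We use this below without comment. Let
$$\D(u^1,\dots,u^k)=\int_{t_0}^te^{-(t-t')L}\px(u^1\cdots u^k)\,dt',$$
where the superscripts are labels and, for rough functions, the integral is defined by summing over types. We write $\D(u)=\D(u,\dots,u)$.

\begin{proposition}\label{prop:duh}
For $r\geq\sigma$ and $M\geq C_3K$ we have
$$\|P_M\D(u^1,\dots,u^k)\|_V\les_r M^{-r-\delta}\sum_j\|u^j\|_{Z^r}\prod_{i\neq j}\|u^i\|_Y.$$
\end{proposition}

\begin{proof}
We use \eqref{dual}. The test function $\px P_Mv$ has type $M$ and norm $O(M^{1+\sigma})$. Consider the terms in which the largest type among the inputs is $N$, and suppose it belongs to $u^j$. By Proposition~\ref{prop:multi} we may assume $N\geq8cM$. Then $\|u^j_N\|_{(N)}\leq N^{\sigma-r}\|u^j\|_{Z^r}$. The same proposition, with $m=k+1$ and $A=1$, gives the coefficient
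$$M^{1+\sigma}\sum_{N\geq8cM}N^{-1-2\sigma-\delta}N^{\sigma-r}\les M^{-r-\delta}.\qedhere$$
\end{proof}

The local theory provides the base of the induction. Let $X^r$ be the space of functions whose pieces $u_N$ are continuous in time, with the norm $\|u\|_{X^r}=K^r\|u_K\|_V+\|u\|_{Z^r}$. By \eqref{emb}, $\|u\|_Y\les\|u\|_{X^\sigma}$.

\begin{proposition}\label{prop:local}
There is $C_*\geq2$ such that the following holds for all large $K$, with $J=[0,K^{-5}]$. Let $s\geq\sigma$, and let $f\in H^s$ be real with $\|f\|_{*K}\leq1$. Then the equation $u=e^{-tL}f-\mu\D(u)$ has a unique solution with $\|u-e^{-tL}f\|_{X^\sigma}\leq1$, and $\|u\|_Y\leq C_*$. The map $f\mapsto u$ is Lipschitz into $C^0_tH^s_x$ on $H^s$-bounded sets of such data. If $f\in H^m$ for all $m$ and $\px^{-1}f\in L^2$, then $u$ is smooth. Neither $C_*$ nor the lower bound on $K$ depends on $s$.
\end{proposition}

\begin{proof}
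We first estimate $P_{\leq C_3K}\D$ by \eqref{dual}, assuming $\|u^j\|_Y\leq1$. By \eqref{emb}, the differentiated test function consists of $O(1)$ pieces of norm $O(K^{1+\sigma})$. By Proposition~\ref{prop:multi}, the terms in which some input has type at least $C_3K$ contribute $O(K^{-\sigma-\delta})$. The other terms of $\px(u^1\cdots u^k)$ are bounded in $L^1_tL^2_x$ by
$$|J|K^{1+\alpha+(k-1)\theta}\leq K^{-3/2}\leq K^{-\sigma-\delta}.$$
Together with Proposition~\ref{prop:duh}, this yields for $r\geq\sigma$
\begin{equation}\label{loc}
\|\D\|_{X^{\sigma+\delta}}\les\prod_j\|u^j\|_Y,\qquad
\|\D\|_{X^{r+\delta}}\les_r\sum_j\|u^j\|_{X^r}\prod_{i\neq j}\|u^i\|_Y.
\end{equation}
We have $\|\D\|_{X^\sigma}\leq K^{-\delta}\|\D\|_{X^{\sigma+\delta}}$ and $\|e^{-tL}f\|_Y\les1$. Hence $z\mapsto-\mu\D(e^{-tL}f+z)$ is a contraction on the unit ball of $X^\sigma$, and its fixed point is Lipschitz in $f\in H^s$. Applying the second bound in \eqref{loc} finitely many times, to $u$ and to differences of solutions, gives the same statement in $X^{s+\delta}\subset C^0_tH^s_x$. The last claim follows from this and from applying $\px^{-1}$ to the Duhamel formula.
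\end{proof}

We turn to long intervals. Let $u$ be a smooth solution, and set
$$K'=C_4K,\qquad P=P_{\leq K'},\qquad b=Pu,\qquad F=\px\big(P(u^k)-b^k\big).$$
Then
\begin{equation}\label{beq}
b_t+Lb+\mu\px(b^k)=-\mu F.
\end{equation}
The next proposition says that $F$ moves little mass or energy. The same is true when the mass is weighted by the distribution function of a fast free wave.

\begin{proposition}\label{prop:flux}
Let $(K,J)$ be admissible and $\|u\|_{Y(K,J)}\leq C_*$. Then
\begin{equation}\label{flux1}
\Big|\iint bF\Big|\les K^{-2\sigma-\delta},\qquad
\Big|\iint b_{xx}F\Big|+\Big|\iint b^kF\Big|\les K^{2-2\sigma-\delta}.
\end{equation}
Moreover, let $v$ be a real free wave of type $M\geq C_2K'$ with $\|v\|_{L^2_x}=1$, and let $A(x,t)=\int_{-\infty}^xv^2(y,t)\,dy$. Then
\begin{equation}\label{flux2}
\Big|\iint AbF\Big|\les K^{2\alpha-\delta}.
\end{equation}
\end{proposition}

\begin{proof}
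Expand $F$ by types. If $N_1,\dots,N_k<C_3K$, then $P$ acts as the identity on each $u_{N_j}$ and on their product. Such terms cancel, and therefore
$$
F=\sum_{\max N_j\geq C_3K}\Big[\px P\Big(\prod_ju_{N_j}\Big)-\px P_{\leq DK'}\Big(\prod_jPu_{N_j}\Big)\Big].
$$
Both $\px P$ and $\px P_{\leq DK'}$ are convolutions with kernels of $L^1$ norm $O(K)$. So each summand is $O(K)$ times an average of products $w_1\cdots w_k$, where $w_j$ has type $N_j$ and norm $O(1)$. The function $b$ is a sum of $O(1)$ pieces $w_0$ of norm $O(1)$ and type $O(K)$. Let $N\geq C_3K$ denote the largest type in a given term. Proposition~\ref{prop:multi} with $m=k+1$ gives
\begin{equation}\label{sum}
\Big|\iint bF\Big|\les K\sum_{N\geq C_3K}N^{-1-2\sigma-\delta}\les K^{-2\sigma-\delta}.
\end{equation}
Replacing $b$ by $b_{xx}$ costs a factor $K^2$.

Next consider $b^kF$. In the terms with $N\geq C_1K'$ we use $b^{k-1}$ as the weight in Proposition~\ref{prop:multi}. Its frequencies are at most $2DK'\leq cN/10$. In the remaining terms $N\approx K$, and we use the proposition with $m=2k$ and weight $1$. In both cases we lose a factor $K^{(k-1)\theta}\leq K^2$ relative to \eqref{sum}. This proves \eqref{flux1}.

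For \eqref{flux2}, note that $bF$ has frequencies in $|\xi|\leq DK'$. So before expanding we may replace $A$ by the bounded function $\widetilde A=P_{\leq DK'}A$. For $N\geq C_1K'$, this is an allowed weight in Proposition~\ref{prop:multi}. For $C_3K\leq N<C_1K'$ we write
$$\widetilde A=P_{\leq K}A+\omega*v^2,\qquad \|\omega\|_{L^1}\les K^{-1}.$$
Here convolution with $\omega$ is the operator $\px^{-1}(P_{\leq DK'}-P_{\leq K})$. The weight $P_{\leq K}A$ is again allowed. The terms treated so far are bounded as in \eqref{sum}, and $K^{-2\sigma-\delta}\leq K^{2\alpha-\delta}$.

There remain $O(1)$ terms with the weight $\omega*v^2$. In these, all types are below $C_1K'\leq M/8$, so \eqref{bil} applies to the product of any factor with any translate $v^y$ of $v$. Their contribution is at most a constant times
\begin{multline*}
K\|\omega\|_{L^1}\sup_y\|v^yw_0\|_{L^2}\|v^yw_1\|_{L^2}\prod_{j=2}^k\|w_j\|_{L^\infty}\\
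\les K^{2\alpha}M^{-2+2\eps}K^{(k-1)\theta}\les K^{2\alpha-\delta},
\end{multline*}
by \eqref{par2}.
\end{proof}

We can now carry out the inductive step. For $\gamma=0$ we denote the energy by $E(w)=\int\big(\frac12w_x^2-\frac{\mu}{k+1}w^{k+1}\big)dx$.

\begin{proposition}\label{prop:step}
Let $(K,J)$ be admissible, and let $u$ be a smooth solution on $J$ with $\sup_{t\in J}\|u(t)\|_{*K}\leq1$. Suppose that $J$ is the union of $n\leq K^{\delta/2}$ consecutive intervals $J_i$ with $\|u\|_{Y(K,J_i)}\leq C_*$. Then
$$\|u\|_{Y(K',J)}\leq C_*.$$
Moreover, for $M>K'$ and $t\in J$,
\begin{align}
\big\|P_M\big(u-e^{-(t-t_0)L}u(t_0)\big)\big\|_V&\les M^{-\sigma-\delta/2},\label{a}\\
\big|\|P_{\leq K'}u(t)\|_{L^2}^2-\|P_{\leq K'}u(t_0)\|_{L^2}^2\big|&\les K'^{\,-2\sigma-\delta/2},\label{b}\\
\big|E(P_{\leq K'}u(t))-E(P_{\leq K'}u(t_0))\big|&\les K'^{\,2-2\sigma-\delta/2}\quad\text{if }\gamma=0.\label{c}
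\end{align}
\end{proposition}

\begin{proof}
The Duhamel integral over $J$ is the sum of the integrals over the $J_i$, each continued as a free wave. So Proposition~\ref{prop:duh} with $r=\sigma$ bounds the left side of \eqref{a} by $O(nM^{-\sigma-\delta})$. This proves \eqref{a}, and it shows that $\|P_Mu\|_{(M)}\leq2$ on $J$ for $M>K'$. By \eqref{beq},
$$
\frac d{dt}\int b^2=-2\mu\int bF,\qquad \frac d{dt}E(b)=\mu\int(b_{xx}+\mu b^k)F\quad\text{if }\gamma=0.
$$
Summing \eqref{flux1} over the $J_i$ gives \eqref{b} and \eqref{c}.

It remains to bound $\|b\|_{(K')}$ on $J$. By hypothesis,
\begin{equation}\label{bsize}
\|b\|_{L^\infty_tL^2_x}\leq K'^{\alpha},\qquad \|b\|_{L^\infty_{t,x}}\leq K'^{\theta},
\end{equation}
so only the bilinear part of the norm is in question. Let $v$ and $A$ be as in Proposition~\ref{prop:flux}. We have the local conservation laws
\begin{align*}
\partial_t(v^2)&=\px\big[3v_x^2+\gamma(\px^{-1}v)^2-(v^2)_{xx}\big],\\
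\partial_t(b^2)&=\px\big[3b_x^2+\gamma(\px^{-1}b)^2-(b^2)_{xx}-\tfrac{2\mu k}{k+1}b^{k+1}\big]-2\mu bF.
\end{align*}
In the derivative of $\int Ab^2$, the terms with $(v^2)_{xx}$ and $(b^2)_{xx}$ cancel. We obtain the virial identity
\begin{multline*}
\frac d{dt}\int Ab^2=\int\Big[3v_x^2b^2-\gamma v^2(\px^{-1}b)^2\Big]\\
+\int\Big[-3v^2b_x^2+\gamma(\px^{-1}v)^2b^2+\tfrac{2\mu k}{k+1}v^2b^{k+1}\Big]-2\mu\int AbF.
\end{multline*}
Since $\gamma\leq0$, the term with $\px^{-1}b$ is nonnegative and can be dropped. Also $0\leq\int Ab^2\leq K'^{2\alpha}$. By \eqref{flux2}, the integral of the last term over $J$ is $O(nK^{2\alpha-\delta})$, which is at most $K'^{2\alpha}$ for large $K$. Using \eqref{bsize} and \eqref{par2}, we conclude that
$$
3\|v_xb\|_{L^2}^2\leq2K'^{2\alpha}+3\|vb_x\|_{L^2}^2+\|b\,\px^{-1}v\|_{L^2}^2+2K'^2\|vb\|_{L^2}^2.
$$
The same bound holds for every translate $v^y$ of $v$. Let $Z=\sup_y\|v^yb\|_{L^2}$, which is finite. By frequency localization, $v$ is the convolution of $v_x$ with a kernel of $L^1$ norm $O(M^{-1})$. Likewise, $\px^{-1}v$ is the convolution of $v$ with a kernel of $L^1$ norm $O(M^{-1})$, and $b_x$ is the convolution of $b$ with a kernel of $L^1$ norm $O(K')$. Minkowski's inequality therefore gives
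\begin{equation}\label{Z}
M^2Z^2\leq C\big(K'^{2\alpha}+K'^2Z^2\big),
\end{equation}
with an absolute constant $C$. We require $C_2^2\geq2C$. Since $M\geq C_2K'$, it follows that $Z\les K'^\alpha M^{-1}$.

Taking real and imaginary parts extends this to complex free waves. We apply Lemma~\ref{lem}(b) with $A_2=|J|^{1/2}K'^\theta$. For every $w$ of type $M\geq C_2K'$ we get
$$\|bw\|_{L^2_{t,x}}\les K'^\alpha M^{-1}\log^2M\,\|w\|_V.$$
For large $K$, the factor $M^\eps$ exceeds $\log^2M$ times the implicit constant. Hence $\|b\|_{(K')}\leq1$, and so $\|u\|_{Y(K',J)}\leq2\leq C_*$.
\end{proof}

The constant $C_*$ is the same in the hypothesis and in the conclusion, so the step can be repeated. This gives the main estimate of the paper.

\begin{proposition}\label{prop:long}
Let $0<\eta<1$, $s\geq\sigma$, and $0\leq a<\delta$. There is $B\geq1$ with the following property. Let $T\geq2$ and $K_0\geq\exp(B\sqrt{\log T})$. Let $u$ be a smooth solution on $J=[0,T_1]$, where $T_1\leq T$, and suppose that
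\begin{equation}\label{H}
\sup_{t\in J}\|u(t)\|_{*K_0}\leq1.
\end{equation}
Then \eqref{a}, \eqref{b} and \eqref{c} hold on $J$ for some $K'\in[K_0,K_0^{1+\eta}]$, and
\begin{equation}\label{smooth}
\sup_{t\in J}\|u(t)-e^{-tL}f\|_{H^{s+a}}\les\|f\|_{H^s}+K_0^{C},\qquad C=C(s).
\end{equation}
\end{proposition}

\begin{proof}
If $B$ is large, then $(K,J')$ is admissible for all $K\geq K_0$ and $J'\subset J$. Let $K_j=C_4^jK_0$ and $n=\lfloor K_0^{\delta/2}\rfloor\geq K_0^{\delta/4}$. We claim that
$$\|u\|_{Y(K_j,J')}\leq C_*\qquad\text{whenever }J'\subset J,\ \ |J'|\leq n^jK_0^{-5}.$$
For $j=0$ this is Proposition~\ref{prop:local}, and Proposition~\ref{prop:step} passes from $j$ to $j+1$. The claim covers $J'=J$ when
$$j=\Big\lceil\frac4\delta\Big(5+\frac{\log T}{\log K_0}\Big)\Big\rceil\les1+B^{-2}\log K_0.$$
For large $B$, this value of $j$ satisfies $K_j\leq K_0^{1+\eta}$. The last step of the induction gives \eqref{a}--\eqref{c} with $K'=K_j$.

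From now on let $K=K_j$, so that $\|u\|_{Y(K,J)}\leq C_*$. The norm $\|u\|_{Z^s}$ is finite because $u$ is smooth. For $K<M<C_3K$ we have $M^s\|u_M\|_V\les K^{s-\sigma}$. For $M\geq C_3K$, Proposition~\ref{prop:duh} gives
\begin{equation}\label{gain}
\|P_M(u-e^{-tL}f)\|_V\les M^{-s-\delta}\|u\|_{Z^s}.
\end{equation}
Thus $\|u\|_{Z^s}\les\|f\|_{H^s}+K^{s-\sigma}+K^{-\delta}\|u\|_{Z^s}$. The last term can be absorbed when $B$ is large. Since $a<\delta$, the bound \eqref{gain} then controls the high frequencies in \eqref{smooth}. By \eqref{H}, the frequencies below $C_3K$ contribute $O(K^{\alpha+|s+a|})$.
\end{proof}

We now prove the theorems. In each proof we fix $T\geq2$, and we let $K_0$ be the least power of $2$ with $K_0\geq\exp(B\sqrt{\log T})$. The constant $B$ may be increased depending on the norm of the data. With this choice, \eqref{smooth} is the estimate \eqref{main}.

We approximate $f$ by the functions $f_n$ with $\widehat{f_n}=\widehat f\,\mathbf 1_{1/n\leq|\xi|\leq n}$, whose solutions are smooth. For each choice of parameters below, $\|g\|_{*K}\les K^{-\nu}\|g\|_{H^s}$ for some $\nu>0$. So Proposition~\ref{prop:local} gives local well-posedness in $H^s$, with a time of existence that depends only on the norm. If \eqref{H} and \eqref{smooth} hold on $[0,T]$ for all the approximations, then finitely many applications of that proposition show that they converge in $C^0_tH^s_x$. The limit satisfies \eqref{smooth} and depends continuously on $f$. It therefore suffices to verify \eqref{H} for smooth solutions.

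\begin{proof}[Proof of Theorem~\ref{thm1}]
Choose $\max(0,-s)<\alpha<\frac16$, and let $\theta=\frac12+\alpha$ and $\sigma=-\alpha$. Then \eqref{par} holds with $\delta_0=\frac12-3\alpha$. Taking $\alpha$ close to $\max(0,-s)$ and $\eps$ small, we have $\delta>a$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{star}
\|g\|_{*K_0}\les\sup_{N\geq K_0}N^{-\alpha}\|P_{\leq N}g\|_{L^2}.
\end{equation}
Fix $\beta$ with $\max(0,-s,\alpha-\frac\delta4)<\beta<\alpha$, and fix $\eta$ with $\beta(1+\eta)<\alpha$. In the rest of this proof, constants may depend on $\|f\|_{H^s}$. We have $\|P_{\leq N}f\|_{L^2}\les N^\beta$, so $\|f\|_{*K_0}\leq\frac12$ for large $B$.

Suppose that the solution exists and satisfies \eqref{H} on $[0,T_1]$ for some $T_1\leq T$. Let $K'$ be given by Proposition~\ref{prop:long}. By \eqref{b} and \eqref{a},
$$\|P_{\leq K'}u(t)\|_{L^2}\les K'^\beta,\qquad \|P_Mu(t)\|_{L^2}\les M^\beta\quad\text{for }M>K'.$$
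Hence for all $N\geq K_0$
$$\|P_{\leq N}u(t)\|_{L^2}\les\max(N,K')^\beta\leq N^{\beta(1+\eta)}.$$
By \eqref{star}, $\|u(t)\|_{*K_0}\leq\frac12$ on $[0,T_1]$ if $B$ is large, independently of $T$ and $T_1$. The function $t\mapsto\|u(t)\|_{*K_0}$ is continuous for smooth solutions. As long as it is at most $1$, Proposition~\ref{prop:local} continues the solution by the fixed time $K_0^{-5}$. By a continuity argument, the solution exists and satisfies \eqref{H} on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\theta=\alpha$ and $\sigma=\frac12$. Then $\delta_0=1-(k-1)\alpha$, so \eqref{par} holds and $\delta>a$ if $\alpha$ and $\eps$ are small. We have $\|g\|_{*K_0}\les K_0^{-\alpha}\|g\|_{H^1}$. On any compact subinterval of $I$ containing $0$, the smooth approximations exist and are bounded in $H^1$ by $R+1$ for large $n$, by Proposition~\ref{prop:local}. So \eqref{H} holds there once $B$ is large in terms of $R$.
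\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Choose $0<\sigma<\min(s,\frac14)$, and let $\theta=\frac{1-\sigma}2$ and $\alpha=\frac\sigma4$. Then \eqref{par} holds with $\delta_0=\frac\sigma2$. Let $\sigma'=\min(s,\sigma+\frac\delta4)$, and choose $\eta$ so that $\sigma'':=1-(1-\sigma')(1+\eta)>\sigma$. Constants may now depend on $\|f\|_{H^s}$ and $\|Q\|_{L^2}-\|f\|_{L^2}$.

Recall that $\|\widehat g\|_{L^1}\les\|g\|_{L^2}^{1/2}\|g_x\|_{L^2}^{1/2}$. It follows that, for large $B$,
\begin{equation}\label{crit}
\|g\|_{L^2}\les1\ \text{ and }\ \|\px P_{\leq N}g\|_{L^2}\les N^{1-\sigma''}\ \text{ for }N\geq K_0
\quad\Longrightarrow\quad\|g\|_{*K_0}\leq\tfrac12.
\end{equation}
This applies to $g=f$. Suppose that \eqref{H} holds on $[0,T_1]$, and let $b=P_{\leq K'}u$ with $K'$ from Proposition~\ref{prop:long}. Since $\|b(t)\|_{L^2}\leq\|f\|_{L^2}<\|Q\|_{L^2}$, the sharp Gagliardo--Nirenberg inequality of Weinstein, \cite{wei}, and \eqref{c} give
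$$
\frac12\Big(1-\frac{\|f\|_{L^2}^4}{\|Q\|_{L^2}^4}\Big)\|b_x(t)\|_{L^2}^2\leq E(b(t))\les\|b_x(0)\|_{L^2}^2+K'^{\,2-2\sigma-\delta/2}\les K'^{\,2-2\sigma'}.
$$
By \eqref{a}, $\|P_Mu(t)\|_{L^2}\les M^{-\sigma'}$ for $M>K'$. Hence for $N\geq K_0$
$$\|\px P_{\leq N}u(t)\|_{L^2}\les\max(N,K')^{1-\sigma'}\leq N^{1-\sigma''}.$$
By \eqref{crit}, $\|u(t)\|_{*K_0}\leq\frac12$. The continuity argument in the proof of Theorem~\ref{thm1} now applies, and \eqref{main} holds for any $a<\delta$.
\end{proof}

\section{Appendix}
We show that \eqref{main} fails for $k=4$ at $s=-\frac16$, for every $a>0$, even on the time interval $[0,1]$. Let $\gamma=0$ and $\mu=1$, and let $q$ be the positive, even, decaying solution of $q''+q^4=q$. For $\lambda\geq1$, the soliton
$$u_\lambda(x,t)=\lambda^{2/3}q(\lambda x-\lambda^3t)$$
solves \eqref{eq}. Its initial data $f_\lambda$ satisfy
$$\|f_\lambda\|_{H^{-1/6}}\leq\|f_\lambda\|_{\dot H^{-1/6}}=\|q\|_{\dot H^{-1/6}}<\infty.$$
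At time $t=\lambda^{-3}$ we have
$$u_\lambda(t)-e^{-tL}f_\lambda=\lambda^{2/3}h(\lambda x),\qquad \widehat h(\xi)=\big(e^{-i\xi}-e^{i\xi^3}\big)\widehat q(\xi).$$
The function $h$ is nonzero and does not depend on $\lambda$. Therefore
$$\|u_\lambda(t)-e^{-tL}f_\lambda\|_{H^{-1/6+a}}\gtrsim\lambda^a,$$
which is unbounded as $\lambda\to\infty$. Thus the range of $s$ in \eqref{main} cannot be extended to the scaling exponent.

\end{document}
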